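\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{rem}[defn]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\varepsilon}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\md}{\mathcal{D}}
\newcommand{\mw}{\mathcal{W}_2}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dive}{div}

\title[Contact angle and line tension from particles]{Contact angle and line tension in the deterministic particle approximation of a fourth-order equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thin-film equation, Cahn--Hilliard, deterministic particle approximation, partial wetting, $\Gamma$-convergence, modulated energy}

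\begin{document}

\begin{abstract}
We study how many deterministic particles, interacting through a pair potential of range $\ee$, are needed to approximate the thin-film equation and the fourth-order model of cell-cell adhesion on $\R^d$. In contrast with the porous medium equation, the condition $N\ee^d\to\infty$ is not enough. On the line, for potentials with a repulsive corner, we identify the limit globally in time for all data of bounded energy. It is the free boundary problem of partial wetting, with a contact angle that is an explicit multiple of $\lim (N\ee^2)^{-1}$. For the Morse potential, the expected equation is obtained if and only if $N\ee^2\to\infty$. For smooth potentials in any dimension, the particle energies $\Gamma$-converge to the expected energy if and only if $N\ee^{d+1/2}\to\infty$. At this threshold, when $d\ge2$, a line tension stops the spreading of the film. Above it, for kernels of Bessel type, well-prepared particles converge at an algebraic rate to classical solutions with a moving contact line.
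\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the approximation by deterministic particles of the equation
\begin{equation}\label{CH}\tag{CH}
\partial_t\rho+\dive(\rho\nabla\Delta\rho)+\beta\Delta\rho^2=0\qquad\text{in }(0,\infty)\times\R^d,
\end{equation}
where $\beta\ge0$ and $\rho(t)$ is a probability density. For $\beta=0$ this is the thin-film equation with linear mobility. For $\beta>0$ it is a local model of swarming \cite{BT} and of cell-cell adhesion \cite{FBC,CEFF}. It is the $2$-Wasserstein gradient flow of
\[
\mf[\rho]=\int_{\R^d}\Big(\frac12|\nabla\rho|^2-\beta\rho^2\Big)\dd x,\qquad \mf[\rho]=+\infty\ \text{ if }\rho\notin H^1(\R^d).
\]

The corresponding particle model is obtained by mollifying the energy. Let $G$ be an even kernel of mass one, let $G_\ee=\ee^{-d}G(\cdot/\ee)$, and set
\[
V^\ee=-\Delta G_\ee-2\beta G_\ee,\qquad \mf_\ee[\mu]=\frac12\iint V^\ee(x-y)\dd\mu(x)\dd\mu(y).
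\]
On empirical measures $\mu=\frac1N\sum_{i=1}^N\delta_{X_i}$ the gradient flow of $\mf_\ee$ is
\begin{equation}\label{P}\tag{P}
\dot X_i=v_i:=-\frac1N\sum_{j\ne i}\nabla V^\ee(X_i-X_j),\qquad i=1,\dots,N .
\end{equation}
Formally $\mu$ solves \eqref{CH} in the limit $N\to\infty$, $\ee\to0$. The question is for which relations between $N$ and $\ee$ this is true.

Elbar and Fern\'andez-Jim\'enez \cite{EF} recently derived \eqref{CH} on the torus from such a system, and their work is our starting point. They replace the Laplacian in $V^\ee$ by a difference quotient at a second scale and add an artificial viscosity at a third. Their argument gives convergence along a subsequence when $N$ is doubly exponential in a power of $1/\ee$, and they leave quantitative and sharp results open. Nonlocal-to-local limits for densities are studied in \cite{ES}. The works \cite{PO,OPS} use particles for a regularised thin-film equation with fixed $\ee$.

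For second-order equations the answer is the moderate regime $N\ee^d\to\infty$, in which each particle has many neighbours. Oelschl\"ager \cite{Oel} proved convergence to regular solutions of the quadratic porous medium equation in this regime. Kim and Park \cite{KP} have reached it for higher exponents and compactly supported data, with the help of a vanishing noise. See also \cite{LM,CCP}, and \cite{DIS} for the repulsive Morse potential on the line.

We show that the answer for \eqref{CH} is different. The potential $V^\ee$ carries an extra factor $\ee^{-2}$, and this magnifies the graininess of the particle cloud into a surface energy. Two heuristic computations indicate how.

First let $d=1$ and $\beta=0$, and suppose that $V^\ee$ has a repulsive corner, $(V^\ee)'(0^+)=-\gamma/(2\ee^4)$. In an infinite chain with spacing $h\ll\ee$, the Euler--Maclaurin formula gives for the force transmitted across a point
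\[
\frac1{N^2}\sum_{k\ge1}k\,(V^\ee)'(kh)\approx\frac{\gamma}{24N^2\ee^4}.
\]
This tension does not depend on $h$. It therefore has no effect in the bulk, but it pulls on the ends of the chain. The same is true of the surface tension between a liquid and its substrate, which fixes the contact angle through Young's law.

Second, for any kernel and in any dimension, the mollified density falls from $(N\ee^d)^{-1}$ to zero over a distance $\ee$ at the edge of the cloud. This should cost an energy of order $(N\ee^{d+1/2})^{-2}$ per unit area of the edge.

We make both effects rigorous. The first leads to the thin-film equation with a prescribed nonzero contact angle, for which weak solutions were constructed by Otto \cite{Otto}; see also \cite{BGK,Mel}. In those works, and in the particle method of \cite{PO}, the angle comes from a wetting term included in the energy. Here there is no such term. To our knowledge, this is the first derivation of that free boundary problem from pairwise interacting particles.

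\subsection{Main results}
We write $\jb{x}=(1+|x|^2)^{1/2}$ and $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}\dd x$.

\begin{defn}[Kernels]\label{def:kernel}
An even function $G\in L^1(\R^d)$ is admissible if $\int G=1$, $\widehat G\ge0$ and $\int|\xi|^2\widehat G<\infty$. An admissible kernel is called
\begin{enumerate}[label=\textup{(\alph*)}]
\item pointed, if $d=1$, $\widehat G>0$, $G$ agrees on $[0,\infty)$ with a Schwartz function, and
\[
\gamma:=2G'''(0^+)>0;
\]
\item smooth, if $\widehat G\le C\jb\xi^{-2s-2}$ for some integer $s>2d$;
\item of Bessel type, if for some $k\ge 2d+2$
\[
C^{-1}\jb\xi^{-2k}\le\widehat G\le C\jb\xi^{-2k},\qquad |\nabla\widehat G|\le C\jb\xi^{-2k-1},\qquad |G|+|x||\nabla G|\le C\jb x^{-d-3}.
\]
\end{enumerate}
\end{defn}

Admissible kernels are of class $C^2$. The main pointed example is the \emph{Morse kernel} $G=e_{\ell_1}*e_{\ell_2}$, where $e_\ell=\frac1{2\ell}e^{-|x|/\ell}$ and $0<\ell_1\le\ell_2$. It has $\gamma=(\ell_1\ell_2)^{-2}$. For $\ell_1<\ell_2$, the function $-G''=(e_{\ell_1}-e_{\ell_2})/(\ell_2^2-\ell_1^2)$ is the Morse potential in which repulsion and attraction have equal integrals. Gaussians are smooth, and so are the squared mollifiers $\omega*\omega$, $\omega\in C_c^\infty$, used in \cite{EF}. The kernels $\widehat G=\jb\xi^{-2k}$, $k\ge2d+2$, are of Bessel type. Every kernel of Bessel type is smooth.

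\begin{defn}[Weak solution]\label{def:weak}
A narrowly continuous curve of probability densities, bounded in $H^1(\R^d)$, is a weak solution of \eqref{CH} on a time interval if, in the sense of distributions there,
\[
\partial_t\rho+\Delta\Big(\frac12\Delta\rho^2-\frac12|\nabla\rho|^2+\beta\rho^2\Big)-\dive\dive(\nabla\rho\otimes\nabla\rho)=0 .
\]
\end{defn}

\begin{defn}[Solution with contact angle $\theta$]\label{def:angle}
Let $d=1$ and $\theta\ge0$. Let $\rho$ be a narrowly continuous curve of probability densities on $[0,\infty)$, bounded in $H^1(\R)$, and put $\Omega_t=\{\rho(t)>0\}$. We call $\rho$ a solution with contact angle $\theta$ if:
\begin{itemize}
\item $\rho(t)\in H^3_{\rm loc}(\Omega_t)$ for a.e.\ $t$, and $v=\rho_{xxx}+2\beta\rho_x$, extended by zero outside $\Omega_t$, satisfies
\[
\int_0^\infty\!\!\int_\R\rho v^2<\infty,\qquad \partial_t\rho+\partial_x(\rho v)=0\quad\text{in distributions on }(0,\infty)\times\R;
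\]
\item for a.e.\ $t$, the stress $\sigma(t,x)=\int_{-\infty}^x\rho v$ vanishes at $x=+\infty$ and
\begin{equation}\label{Y}
\sigma=\rho\rho_{xx}-\frac12\rho_x^2+\beta\rho^2+\frac{\theta^2}2\qquad\text{in }\Omega_t .
\end{equation}
\end{itemize}
\end{defn}

The two sides of \eqref{Y} have the same derivative, so the information lies in the constant. By Lemma~\ref{lem:contact}, the one-sided slope exists at every finite endpoint of a component of $\Omega_t$ and obeys Young's law
\begin{equation}\label{young}
\rho_x^2=\theta^2-2\sigma .
\end{equation}
Since $\sigma=0$ at any point with no mass on one side, $|\rho_x|=\theta$ at the outer contact points. In particular this holds at both ends of a single droplet. Between two droplets, $\sigma$ is the force that one exerts on the other, for instance through a chain of particles of vanishing mass. Relaxed forms of the contact angle condition also occur in \cite{BGK,Mel}.

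From now on $\ee_n\to0$, and $\mu_n$ denotes an empirical measure of $N_n$ particles.

\begin{thm}[Emergence of a contact angle]\label{thm:angle}
Let $G$ be pointed and assume that
\[
\theta_n:=\sqrt{\frac{\gamma}{12}}\;\frac1{N_n\ee_n^2}\longrightarrow\theta\in[0,\infty].
\]
Let $\mu_n(t)$ solve \eqref{P} from distinct initial positions, with $\mu_n(0)\to\rho_0$ narrowly and $\sup_n\mf_{\ee_n}[\mu_n(0)]<\infty$. Then $\theta<\infty$ and, along a subsequence, $\mu_n(t)\to\rho(t)$ narrowly for all $t\ge0$. Every such limit has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item It is a solution with contact angle $\theta$, and for a.e.\ $t$
\begin{equation}\label{EI}
\mf[\rho(t)]+\frac{\theta^2}2|\Omega_t|+\int_0^t\!\!\int_\R\rho v^2\le\limsup_{n\to\infty}\mf_{\ee_n}[\mu_n(0)].
\end{equation}
\item If $\theta>0$, it is not a weak solution of \eqref{CH} on any time interval.
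\item If $G$ is the Morse kernel, then $0\le\sigma\le\theta^2/2$ outside $\Omega_t$ for a.e.\ $t$, so no contact slope exceeds $\theta$. If moreover $\theta=0$, then $\rho$ is a weak solution of \eqref{CH} on $(0,\infty)$.
\end{enumerate}
Conversely, let $\theta<\infty$ and let $\rho_0\in H^1(\R)$ be a probability density whose positivity set is a bounded interval $\Omega_0$. If $X_i(0)$ is the quantile of $\rho_0$ of order $(i-\frac12)/N_n$, then the hypotheses hold and $\mf_{\ee_n}[\mu_n(0)]\to\mf[\rho_0]+\frac{\theta^2}2|\Omega_0|$.
\end{thm}

We prove this in Section~\ref{sec:angle}. For the Morse potential it says that the particles approximate \eqref{CH} exactly when $N\ee^2\to\infty$.

\begin{rem}
The critical case is the hydrodynamic limit of a system with no small parameter. Let $\beta=0$ and let $\dot Y_i=\sum_{j\ne i}G'''(Y_i-Y_j)$, so that the pair potential $-G''$ is independent of $N$. Then $X_i(t)=N^{-1/2}Y_i(N^{3/2}t)$ solves \eqref{P} with $\ee=N^{-1/2}$, and the limiting contact angle is $\sqrt{\gamma/12}$. It depends on the potential only through its slope at the origin.
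\end{rem}

We now turn to general dimensions. The relevant parameters are
\[
\delta=\frac1{N\ee^d},\qquad \lambda=\frac{\delta}{\sqrt\ee}=\frac1{N\ee^{d+1/2}} .
\]

\begin{thm}[Line tension and sharp threshold]\label{thm:tension}
Let $d\ge1$ and $\lambda_n\to\lambda_\infty\in[0,\infty]$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every admissible $G$ there is $c>0$ such that, if $\mu_n\to\rho$ narrowly and $\liminf\mf_{\ee_n}[\mu_n]<\infty$, then $\rho\in H^1(\R^d)$, $\lambda_\infty<\infty$ and
\[
\liminf_{n\to\infty}\mf_{\ee_n}[\mu_n]\ge\mf[\rho]+c\,\lambda_\infty^2\,|\{\rho>0\}|^{\frac{d-1}d}.
\]
\item Let $G$ be smooth and $\lambda_\infty<\infty$. If $\rho$ is a compactly supported probability density with $\sqrt\rho$ Lipschitz, there are $\mu_n\to\rho$ with $\limsup\mf_{\ee_n}[\mu_n]\le\mf[\rho]+C(\rho,G)\lambda_\infty^2$.
\end{enumerate}
Consequently, for every smooth $G$ and all sequences $\ee_n\to0$ and $N_n$, the functionals $\mf_{\ee_n}$ restricted to empirical measures of $N_n$ points $\Gamma$-converge narrowly to $\mf$ if and only if $N_n\ee_n^{d+1/2}\to\infty$.
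\end{thm}

Thus no admissible kernel improves on the exponent $d+\frac12$. For $d\ge2$ the extra energy also changes the evolution.

\begin{cor}[Failure at the threshold]\label{cor:fail}
Let $d\ge2$, let $G$ be smooth and let $\lambda_n\to\lambda_\infty\in(0,\infty)$. Let $\mu_n(t)$ solve \eqref{P} with $\mf_{\ee_n}[\mu_n(0)]\le M$ and $\mu_n(0)\to\rho_0$ narrowly, where $\rho_0$ has finite second moment. Then every limit curve $\rho$ satisfies
\[
|\{\rho(t)>0\}|\le\mathcal V:=\Big(\frac{M-\inf\mf}{c\lambda_\infty^2}\Big)^{\frac d{d-1}}\qquad\text{for all }t\ge0 .
\]
If $\beta=0$, or more generally if $\beta\mathcal V^{2/d}$ is smaller than a dimensional constant, then $\rho$ is not a weak solution of \eqref{CH} on $(0,\infty)$.
\end{cor}

Here each particle has about $\ee^{-1/2}$ neighbours, so the failure occurs well inside the moderate regime. Theorem~\ref{thm:tension} and Corollary~\ref{cor:fail} are proved in Section~\ref{sec:tension}. Our last result shows that the threshold is attained by the dynamics.

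\begin{defn}[Classical droplet]\label{def:droplet}
A curve of probability densities on $[0,T]$ is a classical droplet if $\rho=(f_+)^2$ for some $f\in C^\infty([0,T]\times\R^d)$ such that $\{f\ge0\}$ is compact, $\nabla f\ne0$ on $\{f=0\}$, and \eqref{CH} holds in $\{f>0\}$.
\end{defn}

For $\beta=0$, the self-similar solutions of Smyth and Hill \cite{SH} and their perturbations, constructed in every dimension by Seis \cite{Seis}, are classical droplets on all compact intervals of positive times.

\begin{thm}[Convergence above the threshold]\label{thm:rate}
Let $G$ be of Bessel type and let $\rho$ be a classical droplet on $[0,T]$. If $\mw(\mu_n(0),\rho(0))\to0$ and $\mf_{\ee_n}[\mu_n(0)]\to\mf[\rho(0)]$, then the solutions of \eqref{P} satisfy $\sup_{t\le T}\mw(\mu_n(t),\rho(t))\to0$. Such initial data exist if and only if $N_n\ee_n^{d+1/2}\to\infty$. More precisely, there is $C$ such that whenever $\ee+\lambda\le1/C$ one can choose $N$ initial positions for which
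\begin{equation}\label{rate}
\sup_{t\le T}\Big(\mw(\mu(t),\rho(t))+\|G_\ee*\mu(t)-\rho(t)\|_{H^1}\Big)\le C\Big(\ee+\big(N\ee^{d+1/2}\big)^{-1/2}\Big).
\end{equation}
\end{thm}

For example, $N\simeq\ee^{-d-5/2}$ particles give an error $O(\ee)$. No viscosity, second scale or subsequence is needed.

\begin{rem}[Scope]
Theorem~\ref{thm:angle} is global in time and assumes no regularity of the limit, but it does not assert uniqueness. Theorem~\ref{thm:rate} holds as long as a classical droplet exists. For $d\ge2$ we do not identify the limit evolution at the threshold, and our negative results assume a bound on the initial energy. Finally, both effects come from the edge of the cloud. On a torus, which is the setting of \cite{EF}, the particles may cover the whole domain, and then there is no edge.
\end{rem}

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects properties of the energy and of the particle system, and sketches the proofs. Section~\ref{sec:angle} treats the contact angle. Section~\ref{sec:tension} contains the two bounds on the line tension and the failure of spreading. Section~\ref{sec:rate} proves the convergence rate.

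\subsection{Notations and functional settings}
For a kernel $f$ we write $f_\ee=\ee^{-d}f(\cdot/\ee)$, and we always take $\ee\le1$. The norm of $L^p(\R^d)$ is $\|\cdot\|_p$, and $\mw$ is the $2$-Wasserstein distance. Narrow limits are probability measures, identified with their densities when these exist. For a finite signed measure $\nu$ we set
\[
\|\nu\|_\ee^2=(2\pi)^{-d}\int\jb\xi^2\,\widehat G(\ee\xi)\,|\widehat\nu(\xi)|^2\dd\xi .
\]
The dissipation of a configuration is $\md[\mu]=\frac1N\sum_i|v_i|^2$, and $v$ also denotes the function $X_i\mapsto v_i$. Constants $C,c>0$ are independent of $N$ and $\ee$. We use the conventions $0\cdot\infty=0$ and $\infty^0=1$, and we often write $\ee$ for $\ee_n$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Properties of the energy functional}
\begin{lem}\label{lem:energy}
Let $G$ be admissible. For every finite signed measure $\nu$,
\begin{equation}\label{coerc}
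\frac14\|\nu\|_\ee^2-C\sup_{|\xi|^2\le1+4\beta}|\widehat\nu(\xi)|^2\le\mf_\ee[\nu]\le\frac12\|\nu\|_\ee^2 .
\end{equation}
If $\mu_n\to\rho$ narrowly and $\|\mu_n\|_{\ee_n}$ is bounded, then $\rho\in H^1$ and
\begin{equation}\label{excess}
\mf_{\ee_n}[\mu_n]=\mf[\rho]+\frac12\|\mu_n-\rho\|_{\ee_n}^2+o(1).
\end{equation}
In that case $\zeta_{\ee_n}*\mu_n\to\rho$ strongly in $L^2$ and weakly in $H^1$, for every $\zeta\in L^1$ with $\int\zeta=1$ and $|\widehat\zeta|^2\le C\widehat G$.
\end{lem}

\begin{proof}
We have $\widehat{V^\ee}=(|\xi|^2-2\beta)\widehat G(\ee\xi)$, and $|\xi|^2-2\beta\ge\frac12\jb\xi^2$ for $|\xi|^2\ge1+4\beta$. This gives \eqref{coerc}. In the same way, $\mf$ is bounded below on probability densities.

Fatou's lemma gives $\rho\in H^1$. The functions $h_n=\widehat G(\ee_n\xi)^{1/2}(\widehat\mu_n-\widehat\rho)$ are uniformly bounded and tend to zero pointwise, while $\jb\xi h_n$ is bounded in $L^2$. Hence $h_n\to0$ strongly and $|\xi|h_n\to0$ weakly in $L^2$. Expanding the quadratic form at $\mu_n=\rho+(\mu_n-\rho)$ yields \eqref{excess}. The last claim follows because the Fourier transform of $\zeta_{\ee_n}*(\mu_n-\rho)$ is bounded by $C|h_n|$.
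\end{proof}

\subsection{The particle system}
If $G$ is smooth, then $\nabla V^\ee$ is Lipschitz and vanishes at the origin, so \eqref{P} is globally well posed. If $G$ is pointed, then $(V^\ee)'+\frac\gamma2\ee^{-4}\operatorname{sign}$ is bounded and Lipschitz. As long as $X_1<\dots<X_N$ we therefore have
\[
\frac{\mathrm d}{\mathrm dt}(X_{i+1}-X_i)\ge\frac{\gamma}{N\ee^4}-C(\ee)(X_{i+1}-X_i).
\]
So distinct particles never meet and the solution is again global; compare \cite{OPS}. In both cases
\begin{equation}\label{diss}
\frac{\mathrm d}{\mathrm dt}\mf_\ee[\mu]=-\md[\mu],\qquad \partial_t\mu+\dive(v\mu)=0,\qquad\sum_iv_i=0 .
\end{equation}

\begin{lem}[Compactness]\label{lem:compact}
Let $G$ be pointed or smooth. Let $\mu_n(t)$ solve \eqref{P} with $\mu_n(0)\to\rho_0$ narrowly and $\sup_n\mf_{\ee_n}[\mu_n(0)]<\infty$. Then
\[
\sup_{t\ge0}\|\mu_n(t)\|_{\ee_n}+\int_0^\infty\md[\mu_n(t)]\dd t\le C .
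\]
Along a subsequence, $\mu_n(t)\to\rho(t)$ narrowly for all $t\ge0$. Any such limit is bounded in $H^1$, and there is $g\in L^2(0,\infty)$ with $\mw(\rho(t_1),\rho(t_2))\le\int_{t_1}^{t_2}g$ for $t_1<t_2$.
\end{lem}

\begin{proof}
The bound follows from \eqref{coerc} and \eqref{diss}. Following the particles gives $\mw(\mu_n(t_1),\mu_n(t_2))\le\int_{t_1}^{t_2}\md[\mu_n]^{1/2}$. The curves are thus equicontinuous, and tight at each time, so the Arzel\`a--Ascoli theorem applies. Take for $g$ a weak limit of $\md[\mu_n]^{1/2}$ and use the narrow lower semicontinuity of $\mw$.
\end{proof}

\subsection{Sketch of proof}
Compactness for \eqref{CH} is usually drawn from the entropy, which bounds $\rho$ in $L^2_tH^2_x$. No such bound can hold in Theorem~\ref{thm:angle}, since the limit has corners. We work instead at a fixed time at which the dissipation is bounded, in the spirit of \cite{SS}. The stress is a quadratic expression in $w=G_\ee*\mu$. It contains the square of a sawtooth function $z$, proportional to $\ee^2w'''$, which jumps at each particle. The chain rule for $z^3$ gives an exact identity, which forces $z^2\rightharpoonup\theta^2$ wherever the limit density is positive. This produces the constant in \eqref{Y}.

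For the lower bound in Theorem~\ref{thm:tension}, we show that a mollified particle density cannot be flat where it is lower than the contribution of one particle. The Modica--Mortola argument \cite{Mod} then bounds the perimeter of the cloud by the energy. For the upper bound we surround the droplet by a thin precursor film and place the particles by equal-weight quadrature.

For Theorem~\ref{thm:rate} we use a modulated energy, following \cite{Oel,Ser}; see \cite{LT} for relative energies in Cahn--Hilliard equations. To handle the contact line we add a nonnegative term that measures the mass outside the droplet.

\section{The contact angle. Proof of Theorem~\ref{thm:angle}}\label{sec:angle}

Throughout this section $d=1$, $G$ is pointed, and the particles are distinct.

\subsection{Two identities}
In the sense of distributions,
\[
G''''=\gamma(\delta_0-K),\qquad \xi^4\widehat G=\gamma(1-\widehat K),
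\]
where $K$ is even, agrees with a Schwartz function on $[0,\infty)$, and has integral one. Let $S^{-j}$ be the class of smooth functions whose $l$-th derivative is $O(\jb\xi^{-j-l})$ for every $l\ge0$. Integration by parts shows that, for $|\xi|\ge1$, $\widehat K$ is a multiple of $\xi^{-2}$ plus an element of $S^{-4}$. Since $\widehat G>0$, it follows that
\begin{equation}\label{symb}
c\jb\xi^{-4}\le\widehat G\le C\jb\xi^{-4},\qquad|\widehat K|^2\le C\widehat G,\qquad \widehat K/\widehat G=1+\xi^2(A+\widehat m),
\end{equation}
with a constant $A$ and a real even function $\widehat m\in S^{-2}$. For the last formula near $\xi=0$, note that $\widehat K/\widehat G$ is smooth, even and equal to one at the origin. By Plancherel's theorem $\jb x^2m$ and $\jb x^2m'$ belong to $L^2$, so $m$ and $\jb xm'$ are integrable. For the Morse kernel, $A=\ell_1^2+\ell_2^2$ and $m=0$.

Given a configuration $\mu$, we put $\theta_{N,\ee}=\sqrt{\gamma/12}\,(N\ee^2)^{-1}$ and
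\[
w=G_\ee*\mu,\quad u=K_\ee*\mu,\quad y=\ee w'',\quad z=\gamma^{-1/2}\ee^2w''',\quad\sigma_\mu(x)=\frac1N\sum_{X_i\le x}v_i .
\]
Then $w\in C^2$, and
\begin{equation}\label{ode}
z'=\gamma^{1/2}\ee^{-2}(\mu-u),\qquad u=w-\ee\,(Ay+m_\ee*y).
\end{equation}
Thus $z$ jumps by $\sqrt{12}\,\theta_{N,\ee}$ at each particle. We take $z$ right-continuous and write $\bar z$ for the mean of its one-sided limits. Since $G'''$ is odd,
\begin{equation}\label{vel}
v_i=\gamma^{1/2}\ee^{-2}\,\bar z(X_i)+2\beta w'(X_i).
\end{equation}

\begin{lem}\label{lem:ident}
Assume $\|\mu\|_\ee\le M$. With constants depending on $M$, $G$ and $\beta$,
\begin{equation}\label{bounds}
\begin{gathered}
\|w\|_{H^1}+\|u\|_{H^1}+\|y\|_2+\|z\|_2\le C,\qquad\|u-w\|_2\le C\ee,\\
\ee^{1/2}\|w'\|_\infty+\ee^{3/2}\|w''\|_\infty+\ee\|z\|_\infty\le C .
\end{gathered}
\end{equation}
Moreover, as measures on $\R$,
\begin{equation}\label{cubic}
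z^2u=\big(\bar z^2+\theta_{N,\ee}^2\big)\mu-\frac{\ee^2}{3\sqrt\gamma}\,(z^3)',
\end{equation}
and, uniformly on $\R$,
\begin{equation}\label{stress}
\sigma_\mu=ww''-\frac12(w')^2+\frac12z^2+\beta w^2+R+O(\ee^{1/2}).
\end{equation}
Here $|R|\le Cy^2+k_\ee*y^2$ for a fixed nonnegative $k\in L^1(\R)$. For the Morse kernel, $R=-\frac A2y^2$.
\end{lem}

\begin{proof}
\textit{Step 1. The bounds.} The first line of \eqref{bounds} follows from Plancherel's theorem, \eqref{symb} and \eqref{ode}. The bounds on $w'$ and $w''$ follow from $\|f\|_\infty^2\le\|f\|_2\|f'\|_2$. Let $\zeta=\jb x^{-2}$. Then $|G'''|\le C\zeta$ and $|\widehat\zeta|^2\le C\widehat G$, so $\ee|z|\le C\zeta_\ee*\mu\le C\|\zeta_\ee*\mu\|_{H^1}\le C$.

\textit{Step 2. The cubic identity.} Between particles, $(z^3)'=-3\gamma^{1/2}\ee^{-2}z^2u$. At a particle $z$ jumps by $j=\gamma^{1/2}\ee^{-2}N^{-1}$, and $z^3$ jumps by
\[
(\bar z+j/2)^3-(\bar z-j/2)^3=3j\,(\bar z^2+j^2/12).
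\]
Together these give \eqref{cubic}.

\textit{Step 3. The stress.} In the same way, $(z^2/2)'=\gamma^{1/2}\ee^{-2}\bar z\mu-uw'''$. By \eqref{vel},
\begin{equation}\label{sigmaprime}
\sigma_\mu'=v\mu=(z^2/2)'+uw'''+2\beta w'\mu .
\end{equation}
By \eqref{ode}, $uw'''=(ww''-\frac12(w')^2)'-(Ay+m_\ee*y)y'$. Define
\[
R(x)=-\frac A2y(x)^2-y(x)\,(m_\ee*y)(x)-\int_0^\infty(m_\ee)'(h)\int_0^hy(x+\tau-h)\,y(x+\tau)\dd\tau\dd h .
\]
The $x$-derivative of the inner integral is $y(x)(y(x+h)-y(x-h))$. As $(m_\ee)'$ is odd, we obtain $R'=-(Ay+m_\ee*y)y'$. Young's inequality gives the bound on $R$, with $k(x)=|m(x)|+\int_{|x|}^\infty|m'|$.

Finally, $\mu=u+\gamma^{-1}\ee^4w''''$ gives
\[
2\int_{(-\infty,x]}w'\dd\mu=w^2+2\int_{-\infty}^xw'(u-w)+\frac{\ee^4}\gamma\big(2w'w'''-(w'')^2\big)=w^2+O(\ee^{1/2}),
\]
by \eqref{bounds}. Integrating \eqref{sigmaprime} from $-\infty$ proves \eqref{stress}.
\end{proof}

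Integrating \eqref{cubic} over $\R$, we see that $\|\mu\|_\ee\le M$ implies
\begin{equation}\label{thetabound}
\theta_{N,\ee}^2\le\|u\|_\infty\|z\|_2^2\le C(M).
\end{equation}

\subsection{Configurations with bounded dissipation}

\begin{prop}\label{prop:static}
Let $\mu_n\to\rho$ narrowly, with $\|\mu_n\|_{\ee_n}+\md[\mu_n]\le C$ and $\theta_n\to\theta$. Put $\Omega=\{\rho>0\}$. Then $\rho\in H^3_{\rm loc}(\Omega)$. With $v=(\rho'''+2\beta\rho')\ind_\Omega$ and $\sigma(x)=\int_{-\infty}^x\rho v$, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The particle fluxes $v_n\mu_n$ converge narrowly to $\rho v$, and $\int\rho v^2\le\liminf\md[\mu_n]$.
\item $\sigma(+\infty)=0$, and \eqref{Y} holds in $\Omega$.
\item $\liminf\mf_{\ee_n}[\mu_n]\ge\mf[\rho]+\frac{\theta^2}2|\Omega|$.
\item For the Morse kernel, $\sigma\ge0$ outside $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
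We write $w_n,u_n,y_n,z_n,R_n,\sigma_n$ for the functions attached to $\mu_n$. By Lemma~\ref{lem:energy}, $w_n$ and $u_n$ converge to $\rho$ in $L^2$ and are bounded in $H^1$. Hence they converge uniformly.

\textit{Step 1. The flux.} By the Cauchy--Schwarz inequality, $\int_E|v_n|\dd\mu_n\le C\mu_n(E)^{1/2}$ for every Borel set $E$. So the fluxes are tight, $|\sigma_n|\le C$, and
\begin{equation}\label{modulus}
|\sigma_n(x')-\sigma_n(x)|\le C\mu_n([x,x'])^{1/2}\qquad(x<x').
\end{equation}
By \cite[Theorem 5.4.4]{AGS}, along a subsequence $v_n\mu_n\to\rho\tilde v$ narrowly, with $\int\rho\tilde v^2\le\liminf\md[\mu_n]$. Since $\rho$ has no atoms, $\sigma_n\to\tilde\sigma:=\int_{-\infty}^x\rho\tilde v$ pointwise. Also $\tilde\sigma(+\infty)=0$, because $\sum_iv_i=0$. We show below that $\tilde v=v$ in $\Omega$, so the whole sequence converges.

\textit{Step 2. The sawtooth.} By \eqref{vel} and \eqref{bounds},
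\[
\int\bar z_n^2\dd\mu_n\le C\ee^4\big(\md[\mu_n]+\|w_n'\|_\infty^2\big)\le C\ee^3,\qquad\ee^2\|z_n^3\|_1\le C\ee .
\]
Hence \eqref{cubic} gives $z_n^2u_n\to\theta^2\rho$ in distributions. Since $z_n^2$ is bounded in $L^1$ and $u_n\to\rho$ uniformly, $z_n^2\rho\to\theta^2\rho$ against all functions in $C_c(\R)$. Dividing the test function by $\rho$, we obtain
\begin{equation}\label{zlimit}
\int\varphi z_n^2\to\theta^2\int\varphi\qquad\text{for all }\varphi\in C_c(\Omega).
\end{equation}

\textit{Step 3. Absence of other oscillations.} By \eqref{stress} and \eqref{bounds}, $w_nw_n''$ is bounded in $L^1_{\rm loc}(\R)$. Let $I\subset\Omega$ be a compact interval. For large $n$ we have $w_n\ge c$ on $I$, so $\|w_n''\|_{L^1(I)}\le C$. The embedding $W^{1,1}(I)\subset L^2(I)$ is compact, hence $w_n'\to\rho'$ in $L^2(I)$. Moreover
\[
\int_Iy_n^2\le\ee^2\|w_n''\|_\infty\|w_n''\|_{L^1(I)}\le C\ee^{1/2}.
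\]
Since $y_n$ is bounded in $L^2(\R)$ and $k\in L^1$, it follows that $R_n\to0$ in $L^1_{\rm loc}(\Omega)$.

\textit{Step 4. The limit stress.} We write $ww''=\frac12(w^2)''-(w')^2$ in \eqref{stress} and pass to the limit. In distributions on $\Omega$,
\[
\tilde\sigma=\frac12(\rho^2)''-\frac32(\rho')^2+\beta\rho^2+\frac{\theta^2}2 .
\]
Thus $\rho\in W^{2,1}_{\rm loc}(\Omega)$ and $\rho\rho''=\tilde\sigma+\frac12(\rho')^2-\beta\rho^2-\frac{\theta^2}2$. The right side is continuous, so $\rho\in C^2(\Omega)$. As $\tilde\sigma'=\rho\tilde v\in L^2$, we get $\rho\in H^3_{\rm loc}(\Omega)$. Differentiating gives $\tilde v=v$ in $\Omega$. This proves (a) and (b).

\textit{Step 5. The energy.} Given $\tau>0$, choose $L$ such that $\xi^4\widehat G(\xi)\le(1+\tau)\gamma$ for $|\xi|\ge L$. Let $J$ be a Schwartz function with $0\le\widehat J\le1$ and $\widehat J=1$ on $[-L,L]$. Since $\rho\in H^1$,
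\[
\|z_n-J_\ee*z_n\|_2^2\le\frac{1+\tau}{2\pi}\int_{|\ee\xi|\ge L}\xi^2\widehat G(\ee\xi)|\widehat\mu_n|^2\le(1+\tau)\|\mu_n-\rho\|_\ee^2+o(1).
\]
By Step 3, $J_\ee*z_n=\gamma^{-1/2}(J')_\ee*y_n\to0$ in $L^2_{\rm loc}(\Omega)$. By \eqref{zlimit}, the left side therefore has lower limit at least $\theta^2|\Omega|$. We let $\tau\to0$ and use \eqref{excess} to obtain (c).

\textit{Step 6. The sign of the stress.} Let $G$ be the Morse kernel and $\rho(x_0)=0$. If $\rho$ vanishes on one side of $x_0$, then $\sigma(x_0)=0$. Otherwise, given $\eta>0$, choose $x_1<x_0<x_2$ with $\rho(x_1),\rho(x_2)>0$ and $\int_{x_1}^{x_2}\rho\le\eta$. For large $n$ the minimum of $w_n$ over $[x_1,x_2]$ is attained at an interior point $\bar x_n$, where $w_n'=0$ and $w_n''\ge0$.

Now $w_n-\ell_1^2\ee^2w_n''=(e_{\ell_2})_\ee*\mu_n\ge0$, and the same holds with $\ell_1,\ell_2$ exchanged. Averaging gives $w_n-\frac A2\ee^2w_n''\ge0$. So at $\bar x_n$ the identity \eqref{stress} reads
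\[
\sigma_n=w_n''\Big(w_n-\frac A2\ee^2w_n''\Big)+\frac12z_n^2+\beta w_n^2+O(\ee^{1/2})\ge-C\ee^{1/2}.
\]
By \eqref{modulus}, $\sigma(x_0)\ge-C\eta^{1/2}$. Since $\eta$ is arbitrary, (d) follows.
\end{proof}

\subsection{Behaviour at the contact points}

\begin{lem}\label{lem:contact}
Let $\rho\in H^1(\R)$ be a probability density of class $C^2$ in $\Omega=\{\rho>0\}$. Let $\sigma=\int_{-\infty}^x\rho v$ with $\int\rho v^2<\infty$, and assume \eqref{Y} in $\Omega$. Then $\rho'$ has a one-sided limit at every finite endpoint of a component of $\Omega$, and \eqref{young} holds there. Moreover $\sigma\le\theta^2/2$ outside $\Omega$, and in distributions on $\R$
\begin{equation}\label{chi}
\sigma=\frac12(\rho^2)''-\frac32(\rho')^2+\beta\rho^2+\chi,\qquad\chi:=\frac{\theta^2}2\ind_\Omega+\sigma\ind_{\R\setminus\Omega}.
\end{equation}
\end{lem}

\begin{proof}
The function $S=\sigma-\beta\rho^2-\theta^2/2$ is continuous on $\R$, and $\rho\rho''=\frac12(\rho')^2+S$ in $\Omega$. By symmetry it suffices to consider a left endpoint $a$.

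Suppose that $\rho'$ has no limit in $[-\infty,\infty]$ as $x\downarrow a$. Choose $p$ strictly between its lower and upper limits, with $\frac12p^2+S(a)\ne0$. Near $a$, the function $\rho''$ has the same strict sign at all points where $\rho'=p$. So $\rho'$ crosses the level $p$ in one direction only, which is a contradiction.

Hence $\rho'$ has a limit $p_0$, and $p_0\ge0$ because $\rho\ge0=\rho(a)$. If $p_0=+\infty$, then $\rho''>0$ near $a$, so $\rho'$ is bounded above there, which is absurd. Thus $p_0$ is finite and $\rho\le C(x-a)$ near $a$. If $\frac12p_0^2+S(a)\ne0$, then near $a$ the function $\rho''$ has one sign and $|\rho''|\ge c/(x-a)$. This contradicts the finiteness of $p_0$, and \eqref{young} follows.

In particular $\sigma\le\theta^2/2$ at all endpoints, hence on $\partial\Omega$ by continuity. The bound extends to $\R\setminus\Omega$, because $\sigma$ is constant on each interval where $\rho=0$.

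On each component, $(\rho\rho')'=\frac32(\rho')^2+S$, and $\rho\rho'$ tends to zero at the finite endpoints. We integrate by parts against a test function on each component and sum. This gives $\frac12(\rho^2)''=(\frac32(\rho')^2+S)\ind_\Omega$ on $\R$. Since $\rho'=0$ a.e.\ outside $\Omega$, this is \eqref{chi}.
\end{proof}

\subsection{The limit of the evolution}

\begin{proof}[Proof of Theorem~\ref{thm:angle}]
By \eqref{coerc} and \eqref{thetabound}, $\theta<\infty$. Lemma~\ref{lem:compact} gives a convergent subsequence. We fix any such subsequence and write $\md_n(t)=\md[\mu_n(t)]$.

\textit{Step 1. Proof of (i).} By Fatou's lemma, $\md_*=\liminf\md_n$ is integrable on $(0,\infty)$. For a.e.\ $t$, Proposition~\ref{prop:static} thus applies along a subsequence depending on $t$. It gives the regularity of $\rho(t)$, the conditions on $\sigma$, and $\int\rho v^2\le\md_*(t)$. Part (c) of the proposition, \eqref{diss} and Fatou's lemma give \eqref{EI}.

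It remains to pass to the limit in the continuity equation. For $\varphi\in C_c^\infty((0,\infty)\times\R)$ put
\[
a_n(t)=\int\varphi_x\,v_n\dd\mu_n,\qquad a(t)=\int\varphi_x\,\rho v .
\]
Then $|a_n|\le C\md_n^{1/2}$ and $|a|\le C\md_*^{1/2}$. The limit flux in Proposition~\ref{prop:static} depends only on $\rho(t)$. Hence $a_n(t)\to a(t)$ along \emph{every} subsequence on which $\md_n(t)$ is bounded. Such a subsequence can be selected measurably in $t$, so $a$ is measurable. For fixed $L$, dominated convergence gives $\int_{\{\md_n\le L\}}|a_n-a|\to0$. Since $|\{\md_n>L\}|\le C/L$, the Cauchy--Schwarz inequality gives $\int_{\{\md_n>L\}}|a_n-a|\le CL^{-1/2}$. So $a_n\to a$ in $L^1$, and $\partial_t\rho+\partial_x(\rho v)=0$.

\textit{Step 2. Proof of (ii) and (iii).} We have $\partial_t\rho+\sigma_{xx}=0$. By \eqref{chi}, $\rho$ is a weak solution of \eqref{CH} on an interval if and only if $\chi_{xx}=0$ for a.e.\ $t$ in it. As $\chi(t)$ is bounded, this means $\chi(t)\equiv\theta^2/2$. If $\theta>0$ this is impossible, because $|\Omega_t|<\infty$ by \eqref{EI} and $\sigma$ vanishes at infinity. For the Morse kernel, Proposition~\ref{prop:static}(d) and Lemma~\ref{lem:contact} give $0\le\sigma\le\theta^2/2$ outside $\Omega_t$. If also $\theta=0$, then $\chi=0$.

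\textit{Step 3. The quantiles.} Let $F$ be the distribution function of $\rho_0$ and put $\mathsf s(x)=\lfloor x+\frac12\rfloor-x$. Then $\nu_n:=\mu_n(0)-\rho_0=N_n^{-1}s_n'$, where $s_n=\mathsf s(N_nF)$ vanishes outside $\Omega_0$. In particular $\nu_n\to0$ narrowly, and
\[
\frac1{2\pi}\int\xi^2\widehat G(\ee\xi)|\widehat\nu_n|^2=12\,\theta_n^2\int_{\Omega_0}\big(s_n^2-s_n\,K_\ee*s_n\big).
\]
Taking $F$ as the variable of integration, the Riemann--Lebesgue lemma gives $\int s_n^2\to|\Omega_0|/12$. The function $\rho_0s_n$ has a primitive of size $O(1/N_n)$, so $K_\ee*(\rho_0s_n)=O(1/(N_n\ee))\to0$ uniformly. As $\rho_0$ is uniformly continuous, $K_\ee*s_n\to0$ pointwise and boundedly in $\Omega_0$. The displayed quantity therefore tends to $\theta^2|\Omega_0|$. Hence $\|\mu_n(0)\|_\ee$ is bounded, and the proof of Lemma~\ref{lem:energy} shows that $\int\widehat G(\ee\xi)|\widehat\nu_n|^2\to0$. So $\|\nu_n\|_\ee^2\to\theta^2|\Omega_0|$, and \eqref{excess} concludes the proof.
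\end{proof}

\section{The line tension. Proof of Theorem~\ref{thm:tension} and Corollary~\ref{cor:fail}}\label{sec:tension}

\subsection{The cost of an edge}
Let $G$ be admissible, and choose $r_0>0$ with $\widehat G\ge\frac12$ on $B_{r_0}$. Fix a Schwartz function $\zeta\ge0$ with $\int\zeta=1$, $\zeta(0)>0$ and $\operatorname{supp}\widehat\zeta\subset B_{r_0}$. For instance, take the normalised square of a band-limited function. Then $|\widehat\zeta|^2\le2\widehat G$. Choose $c_0,r_1>0$ with $\zeta\ge2c_0$ on $\overline{B_{r_1}}$, and put $h(x)=\jb x^{-2d}$.

\begin{lem}\label{lem:edge}
Let $\mu$ be an empirical measure of $N$ points, $u=\zeta_\ee*\mu$ and $E=\{u<c_0\delta\}$. Then $u^2\le C\ee^2\,h_\ee*|\nabla u|^2$ on $E$, and
\begin{equation}\label{iso}
\big\|\min(u,c_0\delta)^2\big\|_{\frac d{d-1}}\le C\ee\int_E\big(|\nabla u|^2+h_\ee*|\nabla u|^2\big).
\end{equation}
\end{lem}

\begin{proof}
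Write $u=\delta U(\cdot/\ee)$, where $U=\sum_i\zeta(\cdot-y_i)$ and $y_i=X_i/\ee$. Fix $x$ with $U(x)<c_0$ and let $M^2=(h*|\nabla U|^2)(x)$. We must show that $U(x)\le CM$.

We first argue as for Peetre's maximal function \cite{Pee}. Since $U$ is band-limited, $\nabla U=\phi*\nabla U$ for a fixed Schwartz function $\phi$. Hence
\[
|\nabla U(y)|^2\le C(h*|\nabla U|^2)(y)\le C\jb{x-y}^{2d}M^2,
\]
and so $U(y)-U(x)\le C\jb{x-y}^{d+1}M$ for all $y$.

Tile $\R^d$ by cubes $Q$ of diameter $r_1$, with centres $y_Q$, and let $n_Q$ be the number of points $y_i$ in $Q$. If $y_i\in Q$, then $U(y_i)\ge2c_0n_Q$. Because $n_Q\ge1$ and $U(x)<c_0$,
\[
c_0n_Q\le U(y_i)-U(x)\le C\jb{x-y_Q}^{d+1}M .
\]
The resulting bound on $n_Q$ is trivial for empty cubes. As $\zeta$ decays rapidly,
\[
U(x)\le\sum_Qn_Q\sup_{y\in Q}\zeta(x-y)\le CM .
\]
This proves the pointwise bound. The gradient of $\min(u,c_0\delta)^2$ is $2u\nabla u\,\ind_E$. So \eqref{iso} follows from the Sobolev inequality $\|\psi\|_{d/(d-1)}\le C\|\nabla\psi\|_1$ and Young's inequality.
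\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tension}\,\textup{(i)}]
Pass to a subsequence along which the lower limit is a limit. By Lemma~\ref{lem:energy}, $\rho\in H^1$ and
\[
\mathfrak d:=\lim\mf_{\ee_n}[\mu_n]-\mf[\rho]=\frac12\lim\|\mu_n-\rho\|_{\ee_n}^2 .
\]
Moreover $u_n=\zeta_{\ee_n}*\mu_n\to\rho$ in $L^2$, and a.e.\ along a further subsequence. Since $|\widehat\zeta|^2\le2\widehat G$, we have $\limsup\|\nabla u_n-\nabla\rho\|_2^2\le4\mathfrak d$.

The right side of \eqref{iso} is $O(\ee_n)$ and $\rho\not\equiv0$, so $\delta_n\to0$. Thus $\ind_{E_n}\to0$ a.e.\ on $\{\rho>0\}$. Now $\nabla\rho=0$ a.e.\ on $\{\rho=0\}$, and $h_\ee*|\nabla\rho|^2\to\|h\|_1|\nabla\rho|^2$ in $L^1$. Therefore $\int_{E_n}(|\nabla\rho|^2+h_\ee*|\nabla\rho|^2)\to0$. We divide \eqref{iso} by $\ee_n$ and use $|\nabla u_n|^2\le2|\nabla u_n-\nabla\rho|^2+2|\nabla\rho|^2$. This gives
\[
c_0^2\lambda_n^2\,|\R^d\setminus E_n|^{\frac{d-1}d}\le C\mathfrak d+o(1).
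\]
By Fatou's lemma, $\liminf|\R^d\setminus E_n|\ge|\{\rho>0\}|>0$, and the claim follows.
\end{proof}

\subsection{Placing the particles}
Let $G$ be smooth, with $s>2d$ as in Definition~\ref{def:kernel}. We need a uniform version of the existence theorem for equal-weight quadratures \cite{SZ}, and we include a proof.

\begin{lem}\label{lem:quad}
There is $n_0=n_0(d,s)\ge1$ with the following property. For every $n\ge n_0$ and every probability density $g\ge\frac13$ on $[0,1]^d$, there are $x_1,\dots,x_n\in[0,1]^d$ such that $\frac1n\sum_jP(x_j)=\int Pg$ for all polynomials $P$ of degree less than $s$.
\end{lem}

\begin{proof}
Let $\Phi:\R^d\to\R^D$ list the nonconstant monomials of degree less than $s$. The vectors $\partial_j\Phi(y)$, $y\in(0,1)^d$, span $\R^D$, since a polynomial with zero gradient is constant. So $(y_1,\dots,y_D)\mapsto\sum_i\Phi(y_i)$ has surjective differential at some point of $((0,1)^d)^D$, and its image contains a ball $B_r(a_0)$. By repeating points, every vector of $B_{lr}(la_0)$ is a sum of $lD$ values of $\Phi$ on the cube.

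Let $\tau>0$ be small, $l=\lfloor\tau n\rfloor$, $n'=n-lD$ and $a=(n\int\Phi g-la_0)/n'$. Then $|a-\int\Phi g|\le C\tau$. Inverting the Gram matrix of the monomials, we find a polynomial $P_0$ with $\int P_0=0$, $\int\Phi(g+P_0)=a$ and $|P_0|\le C\tau$ on the cube. Fix $\tau=\tau(d,s)$ so that $g+P_0\ge0$.

For $n'$ independent samples from $g+P_0$, the sum $\sum_j\Phi(x_j)$ has mean $n'a$ and variance at most $Cn$. So some choice satisfies $|\sum_j\Phi(x_j)-n'a|\le C\sqrt n$, which is less than $lr$ for $n\ge n_0$. Then $n\int\Phi g-\sum_{j\le n'}\Phi(x_j)\in B_{lr}(la_0)$, and the remaining $lD$ points can be chosen to produce this vector.
\end{proof}

\begin{prop}\label{prop:place}
Let $\rho$ be a compactly supported probability density with $\sqrt\rho$ Lipschitz, and let $\alpha=d/s<\frac12$. There is $C$ such that, if $\ee+\delta\ee^{-\alpha}\le1/C$, some empirical measure $\mu$ of $N$ points satisfies
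\[
\|\mu-\rho\|_\ee\le C(\lambda+\ee^2),\qquad\mw^2(\mu,\rho)\le C(\delta\ee^{-\alpha}+\ee^2).
\]
\end{prop}

Note that $\delta\ee^{-\alpha}\le\lambda$.

\begin{proof}
Since $\ee\jb\xi\le\jb{\ee\xi}$,
\begin{equation}\label{threebounds}
\jb\xi^2\widehat G(\ee\xi)\le C\min\big(\jb\xi^2,\ \ee^{-2},\ \ee^{-2s-2}|\xi|^{-2s}\big).
\end{equation}

\textit{Step 1. The precursor film.} Fix a cube $Q\supset\operatorname{supp}\rho$ such that $r(x)=\operatorname{dist}(x,\partial Q)\ge1$ on $\operatorname{supp}\rho$. With a constant $\kappa$ to be chosen in Step 2, put
\[
p=\Big[\kappa\delta\Big(1+\frac r\ee\Big)^\alpha+\ee^3\Big(1+\frac r\ee\Big)\Big]\ind_Q,\qquad\eta=\int p,\qquad g=(1-\eta)\rho+p .
\]
We have $\eta+\|p\|_\infty\le C(\delta\ee^{-\alpha}+\ee^2)$. By the smallness assumption, $g$ is a probability density, and $\mw^2(g,\rho)\le C\eta$. Because $\alpha<\frac12$,
\begin{equation}\label{layer}
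\int_Q(1+r/\ee)^{2\alpha-2}\dd x\le C\ee .
\end{equation}
Hence $\|p\|_{H^1(Q)}\le C(\lambda+\ee^2)$. Split $p$ into $p\min(r/\ee,1)\in H^1(\R^d)$ and a remainder supported in $\{r\le\ee\}$. The first two bounds in \eqref{threebounds} give
\[
\|p\|_\ee\le C\|p\|_{H^1(Q)}+C\ee^{-1}\|p\|_{L^2(\{r\le\ee\})}\le C(\lambda+\ee^2).
\]
Therefore $\|g-\rho\|_\ee\le C(\lambda+\ee^2)$.

Inside $Q$ we have $|\nabla p|\le p/\ee$. Let $L$ be the Lipschitz constant of $\sqrt\rho$. On $\operatorname{supp}\rho$ we have $p\ge\ee^2$ and $|\nabla\rho|\le2L\sqrt\rho\le L(\rho+\ee^2)/\ee$. So, with $\Lambda=L+1$, which does not depend on $\kappa$,
\begin{equation}\label{slow}
|\nabla\log g|\le\Lambda/\ee,\qquad Ng\ge\kappa\ee^{-d}(1+r/\ee)^\alpha\qquad\text{in }Q .
\end{equation}

\textit{Step 2. A partition.} By a box we mean a product of intervals $B\subset Q$ whose longest side is at most three times its shortest. Its count is $n(B)=N\int_Bg$. Its thirds are the three equal pieces obtained by cutting a longest side.

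If $\operatorname{diam}B>\ee/\Lambda$, then by \eqref{slow} each third has count at least $c_d\kappa\Lambda^{-d}$. Fix $\kappa$ so that this number exceeds $9n_0$. If $\operatorname{diam}B\le\ee/\Lambda$, then $\max_Bg\le3\min_Bg$, so each third has count at least $n(B)/9$. In both cases, if $n(B)>9n_0$, then each third has count at least $n_0$.

Start from $Q$, whose count is the integer $N$; we have $N>9n_0$ since $\operatorname{diam}Q>\ee/\Lambda$. Whenever a box has count greater than $9n_0$, cut it within its middle third into two pieces with integer counts. This is possible because the middle third has count at least one. The pieces are again boxes, with counts at least $n_0$. The process ends with a partition of $Q$ into boxes with integer counts in $[n_0,9n_0]$. Their diameters satisfy
\begin{equation}\label{diam}
h_B\le\ee/\Lambda,\qquad h_B^d\le C|B|\le\frac C{Ng(x)}\quad\text{for all }x\in B .
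\end{equation}

\textit{Step 3. Quadrature.} Map each box affinely onto $[0,1]^d$ and apply Lemma~\ref{lem:quad}. We obtain $n(B)$ points in $B$ which, with weights $1/N$, have the same moments as $g\ind_B$ up to degree $s-1$. Let $\mu$ be the empirical measure of all these points. Then $\mw(\mu,g)\le\ee$.

Let $\varphi$ be a Schwartz function. Since $s>d/2$, the Bramble--Hilbert lemma provides on each box a polynomial $P$ of degree less than $s$ with $\|\varphi-P\|_{L^\infty(B)}\le Ch_B^{s-d/2}\|D^s\varphi\|_{L^2(B)}$. Summing over the boxes,
\[
\Big|\int\varphi\dd(\mu-g)\Big|^2\le\frac C{N^2}\Big(\sum_Bh_B^{2s-d}\Big)\|D^s\varphi\|_2^2 .
\]
We have $\alpha(2s-2d)/d=2-2\alpha$. So \eqref{diam}, \eqref{slow} and \eqref{layer} give
\[
\sum_Bh_B^{2s-d}\le C\int_Q(Ng)^{-\frac{2s-2d}d}\le C\ee^{2s-2d+1}.
\]
By duality and the third bound in \eqref{threebounds},
\[
\|\mu-g\|_\ee^2\le C\ee^{-2s-2}N^{-2}\ee^{2s-2d+1}=C\lambda^2 .
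\]
Together with Step 1, this proves the proposition.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:tension}]
If $\lambda_\infty<\infty$, then $\delta_n\ee_n^{-\alpha}=\lambda_n\ee_n^{1/2-\alpha}\to0$. Part (ii) then follows from Proposition~\ref{prop:place} and \eqref{excess}.

Suppose $\lambda_n\to0$. Part (i) is the lower bound required for $\Gamma$-convergence. Probability densities in $C_c^\infty$ have Lipschitz square roots, and they approximate every probability density in $H^1$ in the norms of $H^1$ and $L^1$. So part (ii) and a diagonal argument give recovery sequences. If $\lambda_n\not\to0$, then part (i), applied along a subsequence, shows that no $\rho\in H^1$ has a recovery sequence.
\end{proof}

\subsection{Failure of spreading}

\begin{proof}[Proof of Corollary~\ref{cor:fail}]
The energy decreases along \eqref{P}, so the volume bound is Theorem~\ref{thm:tension}(i) at time $t$. By Lemma~\ref{lem:compact}, $\mw(\rho(t),\rho_0)\le\int_0^tg$ with $g\in L^2(0,\infty)$, and this is $o(\sqrt t)$. Hence
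\begin{equation}\label{subdiff}
\int|x|^2\rho(t)\dd x=o(t)\qquad\text{as }t\to\infty .
\end{equation}
Suppose that $\rho$ is a weak solution. Test with $R^2\phi(x/R)$, where $\phi\in C_c^\infty$ equals $|x|^2/2$ near the origin, and let $R\to\infty$. This gives
\[
\frac{\mathrm d}{\mathrm dt}\int\frac{|x|^2}2\rho=\frac{d+2}2\|\nabla\rho\|_2^2-\beta d\|\rho\|_2^2 .
\]
The Cauchy--Schwarz inequality gives $\|\rho\|_2^2\ge1/\mathcal V$. Nash's inequality then gives $\|\nabla\rho\|_2^2\ge c_d\|\rho\|_2^{2+4/d}\ge c_d\mathcal V^{-2/d}\|\rho\|_2^2$. If $\beta\mathcal V^{2/d}<c_d/2$, the derivative above is bounded below by a positive constant. This contradicts \eqref{subdiff}.
\end{proof}

\begin{rem}[Below the threshold]
Let $d\ge2$, $\beta=0$, $\delta_n\to0$ and $\lambda_n\to\infty$. No narrowly convergent data have bounded energy. Suppose instead that $\mf_{\ee_n}[\mu_n(0)]\le M\lambda_n^2$, as for the data of Proposition~\ref{prop:place}. Then \eqref{iso} bounds the measure of $\{\zeta_{\ee_n}*\mu_n(t)\ge c_0\delta_n\}$ uniformly in $n$ and $t$. If $G_{\ee_n}*\mu_n(t)\to\rho(t)$ in $L^2$, the same holds for $\zeta_{\ee_n}*\mu_n(t)$, because $\widehat\zeta/\widehat G$ is bounded and tends to one at the origin. So $|\{\rho(t)>0\}|$ is again bounded independently of $t$. In particular, for large $t$ the mollified density cannot converge in $L^2$ to the Smyth--Hill solution.
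\end{rem}

\section{Convergence above the threshold. Proof of Theorem~\ref{thm:rate}}\label{sec:rate}

In this section $G$ is of Bessel type and $\rho=(f_+)^2$ is a classical droplet. Constants may depend on $\rho$ and $T$.

\subsection{Extension of the velocity and a commutator estimate}
The function $q_0=\Delta(f^2)+2\beta f^2$ equals $2|\nabla f|^2>0$ on $\{f=0\}$. Choose a smooth cutoff $0\le\psi\le1$, equal to one on $\{f\ge0\}$ and compactly supported in $\{f>0\}\cup\{q_0>0\}$. Put
\[
q=\psi q_0+1-\psi,\qquad\bb=\nabla q,\qquad D_t=\partial_t+\bb\cdot\nabla .
\]
Then $q-1$ is smooth with compact support, and $q\ge c>0$ on $\{\rho=0\}$. Moreover $\rho\in C^{1,1}$ satisfies $\partial_t\rho+\dive(\rho\bb)=0$ in all of $[0,T]\times\R^d$. Define
\[
\Pi=q-\Delta\rho-2\beta\rho=q\,\ind_{\{\rho=0\}}\ge0 .
\]
The function $\Pi-1$ is bounded and has compact support. The flow of $\bb$ transports the set $\{\rho=0\}$. So, in distributions,
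\begin{equation}\label{Pi}
\partial_t\Pi+\dive(\Pi\bb)=\Sigma:=(D_tq+q\dive\bb)\ind_{\{\rho=0\}},\qquad|\Sigma|\le C\Pi .
\end{equation}

\begin{lem}[Commutator estimate]\label{lem:comm}
For a finite signed measure $\nu$, let $\mathcal C[\nu]=\int\bb\cdot(\nabla V^\ee*\nu)\dd\nu$. Then $|\mathcal C[\nu]|\le C\|\nu\|_\ee^2$.
\end{lem}

\begin{proof}
Let $a(\xi)=\xi\,\widehat{V^\ee}(\xi)$, which is integrable. Passing to Fourier variables and symmetrising under $(\xi,\eta)\mapsto(-\eta,-\xi)$, we get
\[
\mathcal C[\nu]=\frac i{2(2\pi)^{2d}}\iint\widehat\bb(\eta-\xi)\cdot\big(a(\xi)-a(\eta)\big)\,\widehat\nu(\xi)\overline{\widehat\nu(\eta)}\dd\xi\dd\eta .
\]
Put $\mathsf m(\xi)=\jb\xi\jb{\ee\xi}^{-k}$. By Definition~\ref{def:kernel}, $|Da|\le C\mathsf m^2$. Also $\mathsf m(\xi')\le C\jb{\xi'-\xi}^{k+1}\mathsf m(\xi)$ for all $\xi,\xi'$. Integrating along the segment from $\xi$ to $\eta$ gives
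\[
|a(\xi)-a(\eta)|\le C\jb{\xi-\eta}^{2k+3}\,\mathsf m(\xi)\,\mathsf m(\eta).
\]
As $\widehat\bb$ decays rapidly, Young's convolution inequality yields $|\mathcal C[\nu]|\le C\|\mathsf m\widehat\nu\|_2^2\le C\|\nu\|_\ee^2$.
\end{proof}

\subsection{The modulated energy}

\begin{prop}\label{prop:stab}
Let $\mu$ be any solution of \eqref{P} and let $\nu=\mu-\rho$. Then
\[
\sup_{t\le T}\Big(\|\nu(t)\|_\ee^2+\mw^2(\mu(t),\rho(t))\Big)\le C\Big(\|\nu(0)\|_\ee+\|\nu(0)\|_\ee^2+\mw^2(\mu(0),\rho(0))+\ee^2\Big).
\]
\end{prop}

\begin{proof}
Put $\Pi^\ee=q+V^\ee*\rho=(q-G_\ee*q)+G_\ee*\Pi$, and define
\[
\mathcal H=\mf_\ee[\mu]+\mf_\ee[\rho]+\int q\dd\mu=\mf_\ee[\nu]+\int\Pi^\ee\dd\mu .
\]

\textit{Step 1. The derivative of $\mathcal H$.} We have $\frac{\mathrm d}{\mathrm dt}\mf_\ee[\rho]=\mathcal C[\rho]$ and $\mathcal C[\mu]=-\int\bb\cdot v\dd\mu$. Using \eqref{diss} and completing the square,
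\[
\dot{\mathcal H}=-\int|v-\bb|^2\dd\mu+\int D_tq\dd\mu+\mathcal C[\mu]+\mathcal C[\rho].
\]
Expanding $\mathcal C[\mu-\rho]$ and using the equation for $\rho$ gives $\mathcal C[\mu]+\mathcal C[\rho]=\mathcal C[\nu]+\int D_t(V^\ee*\rho)\dd\mu$. Hence
\begin{equation}\label{Hdot}
\dot{\mathcal H}=-\int|v-\bb|^2\dd\mu+\mathcal C[\nu]+\int D_t\Pi^\ee\dd\mu .
\end{equation}

\textit{Step 2. The mass outside the droplet.} Let $J=c\jb x^{-d-3}$ have mass one, and put $\mathcal P=\int J_\ee*\Pi\dd\mu\ge0$. Since $G$ is even and has a finite second moment, $q-G_\ee*q$ and its first derivatives in $(t,x)$ are $O(\ee^2)$. By \eqref{Pi},
\[
D_t(G_\ee*\Pi)(x)=(G_\ee*\Sigma)(x)+\int\big(\bb(x)-\bb(y)\big)\cdot\nabla G_\ee(x-y)\,\Pi(y)\dd y .
\]
Both sides are continuous, so this holds at every point. As $|G|+|x||\nabla G|\le CJ$, the right side is at most $CJ_\ee*\Pi$. Thus
\begin{equation}\label{DPi}
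\int D_t\Pi^\ee\dd\mu\le C(\mathcal P+\ee^2).
\end{equation}

Next we compare $\int\Pi^\ee\dd\mu$ with $\mathcal P$. All derivatives of $J$ are integrable, so $\widehat J$ decays rapidly. Hence $|\widehat G-\widehat J|\le C\min(|\xi|^2,|\xi|\widehat G^{1/2})$. Writing $\mu=\nu+\rho$, we obtain
\[
\|(G_\ee-J_\ee)*\mu\|_2\le C\ee\|\nu\|_\ee+C\ee^2\|\rho\|_{H^2}.
\]
The function $(G_\ee-J_\ee)*\mu$ has integral zero, and $\Pi-1$ is bounded in $L^2$. Therefore
\begin{equation}\label{compare}
\Big|\int\Pi^\ee\dd\mu-\mathcal P\Big|\le C\ee\|\nu\|_\ee+C\ee^2 .
\end{equation}
Since $\Pi\rho=0$, we also have
\begin{equation}\label{Pinit}
\mathcal P=\int(\Pi-1)(J_\ee*\mu-\rho)\le C\|\nu\|_\ee+C\ee^2 .
\end{equation}

\textit{Step 3. The Wasserstein distance.} An optimal plan between $\mu(0)$ and $\rho(0)$ splits $\rho(0)=\sum_i\rho_i$, where $\rho_i$ has mass $1/N$ and is sent to $X_i(0)$. Let $\Psi_t$ be the flow of $\bb$, and set
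\[
Y(t)^2=\sum_i\int|X_i(t)-\Psi_t(y)|^2\dd\rho_i(y).
\]
Then $Y\ge\mw(\mu,\rho)$, with equality at $t=0$. Since $\bb$ is Lipschitz,
\begin{equation}\label{Ydot}
\frac{\mathrm d}{\mathrm dt}Y^2\le CY^2+2Y\Big(\int|v-\bb|^2\dd\mu\Big)^{1/2}.
\end{equation}
Moreover $|\widehat\nu(\xi)|\le|\xi|Y$. So \eqref{coerc} gives $\mf_\ee[\nu]\ge\frac14\|\nu\|_\ee^2-CY^2$.

\textit{Step 4. Conclusion.} By Step 3 and \eqref{compare}, for a large constant $L$,
\[
\mathcal K:=\mathcal H+L(Y^2+\ee^2)\ge\frac18\|\nu\|_\ee^2+\mathcal P+Y^2+\ee^2 .
\]
We combine \eqref{Hdot}, Lemma~\ref{lem:comm}, \eqref{DPi} and \eqref{Ydot}. By Young's inequality, the last term of \eqref{Ydot} is absorbed by the dissipation in \eqref{Hdot}, at the cost of $CY^2$. This gives $\dot{\mathcal K}\le C\mathcal K$. By \eqref{coerc}, \eqref{compare} and \eqref{Pinit}, $\mathcal K(0)$ is bounded by the right side of the claimed estimate. Gr\"onwall's lemma finishes the proof.
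\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
If the initial measures and their energies converge, then $\|\mu_n(0)-\rho(0)\|_{\ee_n}\to0$ by \eqref{excess}. Proposition~\ref{prop:stab} then gives convergence on $[0,T]$. By Theorem~\ref{thm:tension}(i), such data can exist only if $\lambda_n\to0$.

Conversely, $\sqrt{\rho(0)}=f_+(0,\cdot)$ is Lipschitz. So Proposition~\ref{prop:place} provides positions with
\[
\|\nu(0)\|_\ee+\mw^2(\mu(0),\rho(0))\le C(\lambda+\ee^2).
\]
If $\lambda_n\to0$, these data have the required properties by \eqref{excess}. Finally, $|\widehat G-1|\le C|\xi|$ gives
\[
\|G_\ee*\mu-\rho\|_{H^1}\le C\|\nu\|_\ee+C\ee\|\rho\|_{H^2},
\]
and \eqref{rate} follows from Proposition~\ref{prop:stab}.
\end{proof}

\end{document}
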